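# The Sampling Complexity of Symmetric Distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many uniformly random input bits each output bit must read, possibly adaptively, to sample a symmetric distribution on $\{0,1\}^n$. There are two thresholds. With $c\log\log n$ reads, one gets only mixtures of dyadic product distributions and the two parity classes. With $C\log\log n$ reads, one can also prescribe the Hamming weight modulo any fixed power of two. Every other fixed modulus, every nontrivial Hamming slice, and the pair $(x,\mathrm{MAJ}(x))$ require $\Theta(\log n)$ reads. For the middle slice, the previous lower bound at constant error was $\Omega(\log^*\log^* n)$. We also determine the complexity of every symmetric distribution, up to a polynomial and factors of $\log\log n$.

## 1. Introduction

A *decision forest of depth $d$* is a map $f=(f_1,\dots,f_n):\{0,1\}^m\to\{0,1\}^n$ in which each $f_i$ is a decision tree of depth at most $d$. We take $d\ge1$, and $m$ is unrestricted. Every $d$-local function, in which each output depends on at most $d$ inputs, is such a forest.

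Let $P_f$ be the law of $f(r)$ for uniform $r$, and let $\|\cdot\|$ be total variation distance. Let $\mathrm{depth}_\varepsilon(D)$ be the least depth of a forest with $\|P_f-D\|\le\varepsilon$. A distribution $D$ is *symmetric* if $D(x)$ depends only on the Hamming weight $|x|$. The *slice* $U_j$ is the uniform distribution on strings of weight $j$.

### Previous results

Every slice can be sampled in depth $O(\log n)$ with inverse-polynomial error [Vio12, Czu15]; see [FLRS23]. The same holds for every symmetric distribution, by first choosing the weight with $O(\log n)$ shared bits. The known lower bounds are as follows.

- **The middle slice.** Viola [Vio12] proved $\|P_f-U_{n/2}\|\ge2^{-O(d)}-O(1/n)$. He also proved a locality bound of $\Omega(\log n)$ for large error when $m=(1+o(1))n$, and asked for strong bounds with $m$ unrestricted. Kane, Ostuni and Wu [KOW24] obtained $\Omega(\log^*\log^* n)$, both for $U_{n/2}$ and for weights divisible by a fixed $p\ge3$. They showed that the bottleneck in their method is tight and asked for better trade-offs.
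- **Other slices.** Filmus, Leigh, Riazanov and Sokolov [FLRS23] proved a depth bound of $\Omega(\log(n/j)/\log\log(n/j))$ for $j=o(n)$. Viola [Vio23] proved a locality bound of $\Omega(\log n)$ for non-dyadic densities such as $j=n/3$, where single output bits already have the wrong bias. Recent lower bounds for polynomial samplers [KS26, Zho26] also rest on wrong biases.
- **Classification.** For constant locality, [KOW25a] classified the samplable distributions that are uniform on a symmetric set. Then [KOW25b] treated all symmetric distributions. Suppose $f$ is $d$-local, $P_f$ is $\varepsilon$-close to symmetric, and $n$ is large in terms of $d$ and $\varepsilon$. They proved that $P_f$ is $O_d((\log(1/\varepsilon))^{-1/5})$-close to a mixture of dyadic product distributions and the two parity classes. They conjectured a classification with error $O(\varepsilon)$.

### New results

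Let $\mu_\gamma$ be the law of $n$ independent bits of mean $\gamma$. Let $\mu_{\gamma,q,b}$ be $\mu_\gamma$ conditioned on $|x|\equiv b\pmod q$.

**Theorem 1 (classification).** There is an absolute constant $c>0$ such that the following holds for all large $n$. For every forest $f$ of depth $d\le c\log n$, there is a mixture $M$ of distributions $\mu_{\gamma,q,b}$ such that
$$\|D-M\|\le\|D-P_f\|+n^{-c}\qquad\text{for every symmetric }D.$$
Each component is the point mass at $0^n$ or $1^n$, or has $\gamma=a/2^d$ for an integer $0<a<2^d$ and satisfies the following.

- **(a)** $q$ divides $a(2^d-a)$. In particular, $q$ is a power of two if $\gamma=1/2$.
- **(b)** If $d\le c\sqrt{\log n}$, then $q$ is a power of two.
- **(c)** If $d\le c\log\log n$, then either $q=1$, or $q=2$ and $\gamma=1/2$.

Part (c) improves the error in [KOW25b] to $2\varepsilon+n^{-c}$, which is the conjectured linear dependence whenever $\varepsilon\ge n^{-c}$. It also allows adaptive queries and growing depth. Its range of depths is optimal, because new distributions appear just beyond it.

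**Theorem 2 (new samplers).** Let $k\ge1$, let $\gamma\in(0,1)$ be a multiple of $2^{-k}$, and let $q$ divide $2^k$. Then $\mu_{\gamma,q,b}$ can be sampled with error $n^{-\Omega(1)}$ in depth $O(k^4(\log\log n)^2)$. For fixed $k$, it can be sampled with this error by an $O_k(\log\log n)$-local function.

**Theorem 3 (slices).** For every forest $f$ of depth $d$ and every $n/4<j<3n/4$,
$$\|P_f-U_j\|\ge1-O(2^{75d}/\sqrt n).$$

The dependence on $n$ is optimal, as the uniform distribution shows for $j=n/2$.

**Corollary 4.** Fix $0<\varepsilon<1/2$ and $p\ge3$. Then $\mathrm{depth}_\varepsilon$ has the following order.

| Distribution | Depth |
|---|---|
| $U_j$, for any $1\le j\le n-1$ | $\Theta(\log n)$ |
| $(x,\mathrm{MAJ}(x))$, for uniform $x$ and odd $n$ | $\Theta(\log n)$ |
| $\mu_{1/2,p,0}$, with $p$ not a power of two | $\Theta(\log n)$ |
| $\mu_{1/2,p,0}$, with $p$ a power of two | $\Theta(\log\log n)$ |

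For symmetric $D$, let $\kappa_\varepsilon(D)$ be the least $k\ge1$ such that $D$ is $\varepsilon$-close to a mixture of distributions $\mu_{\gamma,q,b}$ with $\gamma\in2^{-k}\mathbb Z$ and $q\mid2^k$. Slices have this form once $2^k>n$, so $\kappa_\varepsilon(D)\le\lceil\log(n+1)\rceil$.

**Corollary 5 (all symmetric distributions).** Fix $0<\varepsilon_1<\varepsilon<\varepsilon_2<1$. For large $n$, every symmetric $D$ satisfies
$$\Omega\big(\kappa_{\varepsilon_2}(D)^{1/2}\big)\le\mathrm{depth}_\varepsilon(D)\le O\big(\kappa_{\varepsilon_1}(D)^4(\log\log n)^2\big).$$

### The main ideas

As in [Vio12, KOW24, KOW25b], we fix inputs that affect many outputs, and we use the fact that low-order moments are multiples of $2^{-O(d)}$. The arguments of [KOW24, KOW25b] then need entire neighborhoods of outputs to have exactly the right law. This is the source of their tower-type losses.

For part (a) we need only pairwise independence. The weight $S=\sum_i f_i$ is an integer polynomial of degree $d$. If $f_i$ is unbiased and uncorrelated with the other outputs, then $4^d\,\mathrm{Cov}(f_i,S)=4^{d-1}$. The left side is an integer combination of the coefficients of $S$ that involve the inputs of $f_i$. Those coefficients therefore have no common odd factor. This yields a local limit theorem for $S$.

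Powers of two are exceptional because the XOR of any number of bits has degree at most $k$ modulo $2^k$. Our sampler is built on this fact.

## 2. Conventions

Logarithms are base two, and $\Lambda=2^d$. Each tree contains fewer than $\Lambda$ variables. The *load* of a variable is the number of trees containing it. At most $\Lambda n/K$ variables have load above $K$. Fixing variables increases neither depth nor loads.

For a forest $g$, write $S=\sum_i g_i$ and $g_J=\prod_{j\in J}g_j$. Write $\chi_A(r)=(-1)^{\sum_{v\in A}r_v}$ and $\mathrm e(\theta)=e^{2\pi\mathrm i\theta}$. Let $\langle\theta\rangle$ be the distance from $\theta$ to $\mathbb Z$. We use two standard facts.

**(F1)** A depth-$t$ tree is a multilinear integer polynomial of degree at most $t$. Every such polynomial $P$ has $\mathbb E[P\chi_A]\in2^{-t}\mathbb Z$ for all $A$.

**(F2)** If such a polynomial is not identically zero modulo an integer $G\ge0$, then it is nonzero modulo $G$ with probability at least $2^{-t}$. Indeed, take a maximal monomial whose coefficient is nonzero modulo $G$. It survives every fixing of the other variables.

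Call output $i$ of $g$ **$(w,\gamma)$-clean** if $\mathbb Eg_i=\gamma$ and $g_i$ is independent of every tuple of at most $w-1$ other outputs. If $w\ge2$, this implies
$$\gamma\in\Lambda^{-1}\mathbb Z\qquad\text{and}\qquad\mathrm{Cov}(g_i,S)=\gamma(1-\gamma).$$

The *overlap* of two nonnegative measures is $\mathrm{ov}(P,D)=\sum_x\min(P(x),D(x))$. It is monotone and subadditive in $P$. For probability measures it equals $1-\|P-D\|$.

## 3. A regularity lemma

After a few queries, a forest either has mostly clean outputs, or lands in a set that all symmetric distributions avoid.

**Lemma 6.** Let $f$ be a forest of depth $d$ and $H$ a set of variables. Let $w\ge2$ be an integer, $h\ge0$, and $0<\delta<1$. Put
$$W=\Lambda^w,\qquad \ell=h+W^9/\delta^2,\qquad u_0=W^7\ell,\qquad u_1=\Lambda^{14}(\ell+|H|).$$
Suppose $u_0,u_1\le n/4$. Then there are a set $B\subseteq\{0,1\}^n$ and a decision tree on the inputs, of depth at most $W^9/\delta^2$ and with some leaves marked *good*, such that:

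1. $D(B)\le2^{-h}\delta$ for every symmetric $D$.
2. With probability at least $1-2\delta$, either $r$ reaches a good leaf or $f(r)\in B$.
3. Each good leaf has a *bias* $\gamma$ such that all but $u_0$ outputs of the restricted forest are $(w,\gamma)$-clean. Moreover, there is a set $T$ of at most $u_1$ outputs such that every output outside $T$ is $(2,\gamma)$-clean under every fixing of the remaining variables of $H$.

*Proof.* Put $(w_0,H_0)=(w,\emptyset)$ and $(w_1,H_1)=(2,H)$. Let $W_j=\Lambda^{w_j}$ and $t_j=\lceil64W_j^2(\ell+|H_j|)\rceil$. Note that $4\le W_j\le W$.

Let $g$ be a restriction of $f$. A *type-$j$ witness* for a pair of outputs $\{i,i'\}$ consists of a set $J\subseteq[n]\setminus\{i,i'\}$ with $|J|<w_j$, and a set $A\subseteq H_j$ of free variables, such that
$$\mathbb E[(g_i-g_{i'})g_J\chi_A]\ne0.$$
By (F1), this expectation has absolute value at least $1/W_j$. Every variable of $A$ must occur in one of the trees involved. So the expression depends on at most $(w+1)\Lambda\le2W$ variables.

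*Construction.* First query all variables of load above $n/(4w\Lambda)$. There are at most $4W^2$ of them. Then perform up to $\lceil2W/\delta\rceil$ rounds of the following kind.

If neither type $j$ has $2w_jt_j$ disjoint pairs with type-$j$ witnesses, mark the current node good and stop.

Otherwise take such a family of pairs, with one witness each. Each set $J$ meets at most $w_j-1$ of the pairs. By Turán's theorem, we can select $t_j$ pairs so that none of their sets $J$ meets a selected pair. Summing over the selected pairs, define
$$Z(x,r)=\frac1{t_j}\sum\pm(x_i-x_{i'})\,x_J\,\chi_A(r)\in[-1,1].$$
Choose the signs so that $\mathbb E\,Z(g(r),r)\ge1/W_j$.

Query every variable that affects more than a $\delta/(32W^3)$ fraction of the terms of $Z(g(r),r)$. There are at most $64W^4/\delta$ of these. If the conditional mean of $Z$ is now at least $1/(2W_j)$, mark the node *bad* and stop. This happens with probability at least $1/(2W)$. Otherwise go on to the next round.

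The tree has depth at most $196W^5/\delta^2\le W^9/\delta^2$. The probability of reaching an unmarked leaf is at most $e^{-1/\delta}\le\delta$.

*Parts 1 and 2.* For each bad leaf, put into $B$ all $x$ such that $Z(x,r)\ge1/(4W_j)$ for some $r$.

At a bad leaf, each term shares a free variable with at most a $\delta/(16W^2)$ fraction of the terms. Hence $\mathrm{Var}\,Z\le\delta/(16W^2)$. By Chebyshev's inequality, $f(r)\in B$ with conditional probability at least $1-\delta$. This proves part 2.

Now fix $r$ and draw $x$ from a symmetric $D$. Swap the two coordinates of each selected pair independently with probability $1/2$. This preserves $D$ and gives the terms of $Z$ independent random signs. By Hoeffding's inequality,
$$\Pr_{x\sim D}[Z(x,r)\ge1/(4W_j)]\le e^{-t_j/(32W_j^2)}\le e^{-2(\ell+|H_j|)}.$$
The function $Z$ depends on $r$ only through $H_j$, and there are at most $2^\ell$ leaves. A union bound gives $D(B)\le e^{-\ell}\le2^{-h}\delta$.

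*Part 3.* At a good leaf, let $T_j$ be the union of a maximal disjoint family of pairs with type-$j$ witnesses. Then
$$|T_j|\le4w_jt_j\le W_j^7(\ell+|H_j|)=u_j.$$
Let $\mathbb E_j$ denote expectation conditioned on the variables of $H_j$. Let $i,i'\notin T_j$, and let $J$ avoid $i,i'$, with $|J|<w_j$. Since there is no witness,
$$\mathbb E_j[g_ig_J]=\mathbb E_j[g_{i'}g_J]\quad\text{identically}.\tag{1}$$

Because of the initial queries, at most $n/4$ outputs share a free variable with a given set of at most $w$ outputs. Also $|T_j|\le n/4$ and $w\le n/4$. So, given $i$ and $J$, we can choose $i'\notin T_j\cup J\cup\{i\}$ sharing no free variable with $J\cup\{i\}$.

Make this choice with $J=\emptyset$. The two sides of (1) then depend on disjoint variables, so they are constant. Thus $\mathbb E_jg_i$ is a single constant $\gamma_j$ for all $i\notin T_j$. For general $J$, the same choice gives $\mathbb E_j[g_ig_J]=\gamma_j\mathbb E_j[g_J]$. These identities give the required independence. Finally, $\gamma_0=\gamma_1$ because some output lies outside $T_0\cup T_1$. Take $T=T_1$. ∎

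## 4. Arithmetic of the Hamming weight

Let $\partial_vS=S|_{r_v=1}-S|_{r_v=0}$, and let $G_v\ge0$ be the gcd of its values. By Möbius inversion, $G_v$ is also the gcd of the coefficients of the monomials of $S$ that contain $v$. Put $\psi(\theta)=\mathbb E\,\mathrm e(\theta S)$.

**Lemma 7.** Let $g$ have depth $d$ and all loads at most $K$, where $K\ge16\Lambda^4$. Then
$$|\psi(\theta)|\le\exp\Big(-K^{-6}\sum_v\langle\theta G_v\rangle^2\Big).\tag{2}$$
Suppose also that at least $n/4$ outputs satisfy $\mathrm{Cov}(g_i,S)=\gamma(1-\gamma)$, where $\gamma=a/\Lambda\in(0,1)$ with $a$ an integer. Put $Q=a(\Lambda-a)$. Then
$$|\psi(\theta)|\le\exp\big(-n\langle\theta Q\rangle^2/K^{10}\big).\tag{3}$$

*Proof.* We first note that if integers $z_1,\dots,z_t\in[-K,K]$ have gcd $G$, then
$$\langle\theta G\rangle\le2K\max_l\langle\theta z_l\rangle.\tag{4}$$
To see this, write $G$ as a sum of terms $\pm z_l$. Order the terms so that the partial sums stay in $[-K,K]$, by stepping toward zero whenever possible. Deleting the steps between repeated partial sums leaves at most $2K$ terms.

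The values of $\partial_vS$ are integers in $[-K,K]$. Call a value *popular* if its probability is at least $1/(3K\Lambda)$. The other values have total probability less than $1/\Lambda$. By (F2), the gcd of the popular values divides all the values, so it equals $G_v$. By (4),
$$\mathbb E\langle\theta\,\partial_vS\rangle^2\ge\frac{\langle\theta G_v\rangle^2}{12K^3\Lambda}.$$

Let $N(v)$ consist of $v$ and the variables that share a tree with it, so $|N(v)|\le K\Lambda$. Greedily color the variables with at most $(K\Lambda)^2$ colors so that the sets $N(v)$ are disjoint within each color class $U$.

Once the variables outside $U$ are fixed, $S$ is a constant plus $\sum_{v\in U}r_v\,\partial_vS$. The coefficients $\partial_vS$ depend on disjoint sets of variables outside $U$. Since $|\cos\pi x|\le1-\langle x\rangle^2$,
$$|\psi(\theta)|\le\prod_{v\in U}\mathbb E\,|\cos(\pi\theta\,\partial_vS)|\le\exp\Big(-\sum_{v\in U}\frac{\langle\theta G_v\rangle^2}{12K^3\Lambda}\Big).$$
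The best color class gives (2).

Now let $i$ satisfy the covariance condition. Let $V_i$ be the set of variables of its tree, and let $G=\gcd_{v\in V_i}G_v$. Write $S=S_0+GS_1$, where $S_0$ does not involve $V_i$ and $S_1$ is an integer polynomial of degree at most $d$. By (F1),
$$Q=\Lambda^2\,\mathrm{Cov}(g_i,S)=G\cdot\Lambda^2\,\mathrm{Cov}(g_i,S_1)\in G\mathbb Z.$$
So $G$ divides $Q$. By (4), some $v\in V_i$ has $\langle\theta G_v\rangle\ge\langle\theta Q\rangle/(2KQ)$. Each variable arises from at most $K$ outputs, and $16Q^2\le K$. Hence $\sum_v\langle\theta G_v\rangle^2\ge n\langle\theta Q\rangle^2/K^4$, and (3) follows. ∎

**Proof of Theorem 3.** Let $K=8\Lambda^{15}$, and let $H$ be the set of variables of load above $K$. Put $\delta^2=8\Lambda^{32}/n$. We may assume $\delta<1$. Apply Lemma 6 with $w=2$ and $h=0$. Then $u_0,u_1\le n/4$.

A good leaf of bias $0$ or $1$ never outputs weight $j$. At any other good leaf, (3) applies after every fixing of $H$ and gives
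$$\Pr[S=j]\le\int_0^1|\psi(\theta)|\,d\theta\le\sqrt\pi\,K^5/\sqrt n.$$
Therefore $\mathrm{ov}(P_f,U_j)\le3\delta+\sqrt\pi K^5/\sqrt n=O(\Lambda^{75}/\sqrt n)$. ∎

Higher-order cleanliness restricts the modulus further. Part 2 of the next lemma adapts the resampling argument of [KOW24].

**Lemma 8.** Let $g$ have depth $d$, and suppose $S\equiv b\pmod q$ on every input. Let $\gamma=a/\Lambda\in(0,1)$.

1. If some output is $(d+1,\gamma)$-clean, then $q$ is a power of two.
2. Suppose all variables outside a set $H$ have load at most $K$, and let $w=\Lambda K$. Suppose all but $n/(2w)$ outputs are $(w,\gamma)$-clean, and more than $n/2$ outputs have mean $\gamma$ under every fixing of $H$. Then either $q=1$, or $q=2$ and $\gamma=1/2$.

*Proof of part 1.* Suppose an odd prime $p$ divides $q$. Expectations of integer-valued functions lie in the ring $\mathbb Z[1/2]$, where we can reduce modulo powers of $p$. Let $i$ be the clean output and put $Y=S-g_i-b$. For $1\le l\le d$, the function $Y^l$ is a combination of products of at most $d$ other outputs. Hence
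$$\gamma\,\mathbb E(Y+1)^l=\mathbb E[g_i(S-b)^l]\equiv0\pmod{p^l},$$
$$(1-\gamma)\,\mathbb EY^l=\mathbb E[(1-g_i)(S-b)^l]\equiv0\pmod{p^l}.$$

The prime $p$ cannot divide both $a$ and $\Lambda-a$. If $p\nmid\Lambda-a$, the second congruence gives $\mathbb EY^l\equiv0\pmod p$ for $1\le l\le d$. Thus $\mathbb E(Y+1)^d\equiv1\pmod p$, and the first congruence gives $p^d\mid a$. If $p\nmid a$, the same argument with the roles exchanged gives $p^d\mid\Lambda-a$. Both are impossible, since $0<a<\Lambda<p^d$.

*Proof of part 2.* Let $N_i$ consist of $i$ and the outputs that share with it a variable outside $H$. This relation is symmetric, and $|N_i|\le w$. So at most $n/2$ of the sets $N_i$ contain an output that is not clean. Choose $i$ such that all of $N_i$ is clean and $g_i$ has mean $\gamma$ under every fixing of $H$.

Let $V$ be the set of variables of tree $i$ outside $H$. Put $Y=\sum_{j\in N_i}g_j$ and $\zeta=\mathrm e(1/q)$. Neither $S\bmod q$ nor $S-Y$ depends on $V$, so $\zeta^Y$ does not depend on $V$. Averaging over $V$ first gives $\mathbb E[(g_i-\gamma)\zeta^Y]=0$.

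On the other hand, the outputs in $N_i$ are independent with mean $\gamma$. Thus
$$0=\gamma(1-\gamma)(\zeta-1)(1-\gamma+\gamma\zeta)^{|N_i|-1}.$$
So either $\zeta=1$, or $\zeta=-1$ and $\gamma=1/2$. ∎

## 5. The law of the weight

In this section and the next, $n$ is large and
$$\lambda=n^{1/2000},\qquad K=\lambda^{20}=n^{1/100},\qquad\Lambda^{32}\le\lambda.$$

**Lemma 9 (local limit theorem).** Let $g$ have depth $d$ and all loads at most $K$. Let $\gamma=a/\Lambda\in(0,1)$, $Q=a(\Lambda-a)$, and $s_0^2=\gamma(1-\gamma)n$. Suppose at least $n/2$ outputs are $(2,\gamma)$-clean. Suppose the mean and standard deviation of $S$ are within $s_0/\lambda$ of $\gamma n$ and $s_0$, respectively.

Then there is a decision tree of depth at most $K^9$ with the following property. At each leaf there are $q\mid Q$ and $b$ such that $S\equiv b\pmod q$ identically, and the law of $S$ is $O(1/\lambda)$-close to the weight law of $\mu_{\gamma,q,b}$.

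*Proof.* For a divisor $p$ of $Q$, let $R_p=\{v:p\nmid G_v\}$, computed for the current restriction. While some divisor $p$ has $0<|R_p|\le K^8$, query all of $R_p$. This makes $S$ constant modulo $p$, so each divisor is used at most once. At most $QK^8\le K^9$ variables are queried.

Fix a leaf. Let $q$ be the least common multiple of the divisors of $Q$ modulo which $S$ is constant, and say $S\equiv b\pmod q$. Every divisor $p$ of $Q$ with $p\nmid q$ has $|R_p|>K^8$.

The queries affected at most $K^{10}$ trees. At most $K^{12}$ outputs shared a variable with these trees, and all other outputs keep their value of $\mathrm{Cov}(g_i,S)$. So (3) applies at the leaf. The mean $\alpha$ and the standard deviation $s$ of $S$ have each moved by at most $K^{10}$. Since $s_0^2\ge n/\lambda$, they are within $2s_0/\lambda$ of $\gamma n$ and $s_0$. Put $\theta_0=K^6/\sqrt n$.

*Large frequencies.* We claim that $|\psi(\theta)|\le e^{-K}$ for $\theta_0<|\theta|\le1/(2q)$. If $\langle\theta Q\rangle\ge\theta_0$, this follows from (3).

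Otherwise $|\theta-l/Q|<\theta_0/Q$ for an integer $l$ with $0<|l/Q|<1/q$. The reduced denominator $p$ of $l/Q$ does not divide $q$. Each of the more than $K^8$ variables $v\in R_p$ has $G_v\le K$, and so
$$\langle\theta G_v\rangle\ge\frac{1-K\theta_0}{Q}\ge\frac1{2Q}.$$
The claim now follows from (2).

*Small frequencies.* We use the Stein–Tikhomirov method [Tik80]. Let $Y_j=g_j-\mathbb Eg_j$, $Y=\sum_jY_j$, and $\xi(u)=\mathbb Ee^{\mathrm iuY}$. Join two outputs if they share a variable. Let $A_j$ and $A'_j$ be the sums of $Y_l$ over the outputs within distance one and two of $j$, respectively. With $\Delta=\Lambda K$, we have $|A_j|\le\Delta$ and $|A'_j|\le\Delta^2$.

Now $Y_j$ is independent of $Y-A_j$, and $Y_jA_j$ is independent of $Y-A_j'$. Therefore
$$\begin{aligned}\mathbb E[Y_je^{\mathrm iuY}]&=\mathbb E[Y_j(1-e^{-\mathrm iuA_j})e^{\mathrm iuY}]\\&=\mathrm iu\,\mathbb E[Y_jA_je^{\mathrm iuY}]+O(u^2\Delta^2)\\&=\mathrm iu\,\mathbb E[Y_jA_j]\,\xi(u)+O(u^2\Delta^3).\end{aligned}$$
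Summing over $j$ gives $\xi'(u)=-us^2\xi(u)+O(nu^2\Delta^3)$. Hence $\xi(u)=e^{-u^2s^2/2}+O(n|u|^3\Delta^3)$. Since $\Delta^3\le K^4$, for $|\theta|\le\theta_0$ we obtain
$$\psi(\theta)=\mathrm e(\alpha\theta)\,e^{-2\pi^2s^2\theta^2}+O(K^{22}/\sqrt n).$$

*Inversion.* Let $\varphi_{\alpha,s}$ be the normal density with mean $\alpha$ and standard deviation $s$. For $j\equiv b\pmod q$, the two estimates give
$$\Pr[S=j]=q\int_{-1/(2q)}^{1/(2q)}\psi(\theta)\,\mathrm e(-j\theta)\,d\theta=q\,\varphi_{\alpha,s}(j)+O(K^{29}/n).$$

The classical local limit theorem gives $\Pr[\mathrm{Bin}(n,\gamma)=j]=\varphi_{\gamma n,s_0}(j)+O(s_0^{-2})$. Expanding in $q$-th roots of unity gives $q\Pr[\mathrm{Bin}(n,\gamma)\equiv b]=1+O(qe^{-s_0^2/q^2})$. So $\mu_{\gamma,q,b}$ gives weight $j$ probability $q\,\varphi_{\gamma n,s_0}(j)+O(K/n)$.

By the mean value theorem, $|\varphi_{\alpha,s}-\varphi_{\gamma n,s_0}|\le O(1/\lambda)\,\varphi_{\gamma n,2s_0}$ pointwise. Sum these estimates over $j\equiv b$ with $|j-\gamma n|\le K\sqrt n$. By Chebyshev's inequality, $S$ lies in this window with probability $1-O(K^{-2})$. The total variation distance is thus $O(1/\lambda+K^{30}/\sqrt n)=O(1/\lambda)$. ∎

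Weights near $0$ or $n$ need a separate argument. We use hypercontractivity, which Lovett and Viola [LV11] applied to sampling lower bounds for codes.

**Lemma 10.** If $f$ has depth $d$, $D$ is symmetric, and $k\ge1$, then
$$\sum_{1\le|x|\le k}\min(P_f(x),D(x))\le\Lambda\,k^{7/6}n^{-1/6}.$$
By complementing the outputs, the same holds for $n-k\le|x|\le n-1$.

*Proof.* Let $\omega(r)=\min\{1,D(f(r))/P_f(f(r))\}$ if $1\le|f(r)|\le k$, and let $\omega(r)=0$ otherwise. The left side equals $\mathbb E\omega$. Put $\omega_i=\omega f_i$. By symmetry of $D$, we have $\mathbb E\omega_i\le k/n$.

Let $\sigma$ reveal each bit of $r$ independently with probability $1/2$. Let $c_i(\sigma)$ indicate that $\sigma$ forces $f_i=1$. If $f_i(r)=1$, then $c_i=1$ with probability at least $1/\Lambda$. If $\mathbb E[\omega\mid\sigma]>0$, then at most $k$ of the $c_i$ equal one. By Cauchy–Schwarz,
$$\frac{\mathbb E\omega}\Lambda\le\mathbb E\sum_ic_i\,\mathbb E[\omega_i\mid\sigma]\le\Big(k\sum_i\mathbb E\big[\mathbb E[\omega_i\mid\sigma]^2\big]\Big)^{1/2}.$$
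The hypercontractive inequality [O'D14, Chapter 9] gives
$$\mathbb E\big[\mathbb E[\omega_i\mid\sigma]^2\big]=\sum_A2^{-|A|}\,\widehat{\omega_i}(A)^2\le\big(\mathbb E\,\omega_i^{3/2}\big)^{4/3}\le(k/n)^{4/3}.$$
Substituting proves the lemma. ∎

## 6. Proof of Theorem 1

**Step 1: splitting into cells.** Let $H$ be the set of variables of load above $K$, so $|H|\le\Lambda n/K$. Apply Lemma 6 with $w=2$, $h=0$, and $\delta=1/\lambda$, and let $B$ be the resulting set. The tree has depth at most $\lambda^3$. Also $u_0\le\lambda^3$ and $u_1\le n/\lambda^{18}$.

At a good leaf of bias $0$ or $1$, the weight is always within $\lambda^3$ of $0$ or $n$.

Consider a good leaf of bias $\gamma\in(0,1)$, with exceptional set $T$. Put $R=\sum_{i\in T}(g_i-\gamma)$. All but $u_0$ of its terms are pairwise independent with mean zero. So
$$(\mathbb ER^2)^{1/2}\le u_0+\sqrt{u_1}\le2\sqrt n/\lambda^9.$$
By Markov's inequality, all but a $1/\lambda$ fraction of the fixings of $H$ satisfy
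$$\mathbb E[R^2\mid r_H]\le4n/\lambda^{17}\le4s_0^2/\lambda^{16}.$$
Under every fixing of $H$, the variable $S-\gamma n-R$ has mean zero and variance $s_0^2(1-|T|/n)$. Hence Lemma 9 applies to all but a $1/\lambda$ fraction of the fixings.

Call the subcubes produced by Lemma 9 *cells*. Each cell $\tau$ has parameters $(\gamma_\tau,q_\tau,b_\tau)$ satisfying (a). The cells are disjoint, and each has codimension at most
$$\lambda^3+|H|+K^9\le h^*:=n/\lambda^{18}.$$
So there are at most $2^{h^*}$ cells.

**Step 2: removing forbidden moduli.** Suppose $d$ is in the range of (b) or (c). Call a cell *forbidden* if it violates the strongest applicable conclusion. For larger $d$, no cell is forbidden.

Apply Lemma 6 inside each forbidden cell $\tau$, with $h=h^*$, $\delta=1/\lambda$, and the following choices.

- For (b), take $w=d+1$ and the empty set of variables.
- For (c), put $K^*=8\Lambda^{15}$. Take $w=\Lambda K^*$ and the set of variables of load above $K^*$.

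If $c$ is small enough, then $W^{16}=2^{16wd}\le\lambda$ in both cases. Thus $u_0\le n/\lambda^{16}\le n/(2w)$ and $u_1\le u_0+n/8\le n/4$. We obtain a set $B_\tau$ with $D(B_\tau)\le2^{-h^*}/\lambda$ for every symmetric $D$.

By Lemma 8, no good leaf inside $\tau$ has bias $\gamma_\tau$. At a good leaf of another bias $\gamma'$, we have $\mathbb E(S-\gamma'n)^2\le(u_0+\sqrt n)^2$ and $|\gamma'-\gamma_\tau|\ge1/\Lambda$. So $|S-\gamma_\tau n|>n/(2\Lambda)$ with probability at least $1/2$ at that leaf. By Lemma 9, this event has probability $O(1/\lambda)$ in $\tau$. The good leaves therefore have total probability $O(1/\lambda)$ in $\tau$, and
$$\Pr[f(r)\in B_\tau\mid r\in\tau]\ge1-O(1/\lambda).$$
Let $B^*$ be the union of $B$ and all the sets $B_\tau$. Then $D(B^*)\le2/\lambda$ for every symmetric $D$.

**Step 3: the mixture.** Let $X$ be the union of the cells that are not forbidden. Write $P_f=P_1+P_2$. Here $P_1$ is the contribution of the inputs that lie in $X$ or have output $0^n$ or $1^n$.

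Apart from mass $O(1/\lambda)$, the measure $P_2$ is supported on $B^*$ and on nonconstant strings of weight within $\lambda^3$ of $0$ or $n$. By Lemma 10, $\mathrm{ov}(P_2,D)=O(1/\lambda)$ for every symmetric $D$.

Define the symmetric measure
$$M_0=\sum_{\tau\subseteq X}\Pr[\tau]\,\mu_{\gamma_\tau,q_\tau,b_\tau}+\Pr[r\notin X,\ f=0^n]\,\mu_0+\Pr[r\notin X,\ f=1^n]\,\mu_1.$$
By Lemma 9, the weight laws of $P_1$ and $M_0$ differ by $O(1/\lambda)$. Passing to weight laws cannot decrease overlap, and it preserves the overlap of two symmetric measures. So $\mathrm{ov}(P_1,D)\le\mathrm{ov}(M_0,D)+O(1/\lambda)$.

Complete $M_0$ to a probability measure $M$ by adding mass at $0^n$. Then $\mathrm{ov}(P_f,D)\le\mathrm{ov}(M,D)+O(1/\lambda)$ for every symmetric $D$. The theorem follows for small enough $c$. ∎

## 7. Proof of Theorem 2

We may assume $q\ge2$. We may also assume $k\le\log n$, since otherwise the general $O(\log n)$ sampler suffices. Let $\pi$ be the law of one bit of mean $\gamma$, and put $w=\lceil20\log n\rceil$.

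We first build short $w$-wise independent strings with a prescribed weight modulo $q$. We then add noise that preserves the weight modulo $q$. The second step is in the spirit of "bounded independence plus noise" [HLV18].

**Lemma 11.** There is an $N$ with $\log N=O(k^2\log\log n)$ such that, for each $a\in\mathbb Z_q$, there is a distribution $\nu_a$ on $\{0,1\}^N$ with these properties:

- Its bits are $w$-wise independent with mean $\gamma$.
- Its weight is always $a$ modulo $q$.
- Each bit is a function of $a$ and of a fixed set of $O(k^3)$ random input bits.

*Proof.* Put $L=16k^2$, $m_0=w^3$, and $R=m_0^{2k^2}$. Take $L$ disjoint groups of $m_0$ vertices. Choose $qR$ independent random sets, each containing one uniformly random vertex from each group.

Consider $j\le w+1$ of these sets. Their symmetric difference can be empty only if, in every group, at least $j/2$ of the choices repeat an earlier choice. This has probability at most
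$$\big(2^j(j/m_0)^{j/2}\big)^L\le m_0^{-jL/4}=R^{-2j}.$$
Since $\sum_{j\ge1}(qR)^jR^{-2j}<1$, we can fix a family in which any $w+1$ sets are linearly independent over $\mathbb F_2$.

Give each vertex $v$ a uniform label $r_v\in\{0,1\}^k$, and put $X_e=\bigoplus_{v\in e}r_v$ for each set $e$. The $X_e$ are uniform and $(w+1)$-wise independent. Fix a function $\rho:\{0,1\}^k\to\{0,1\}$ of mean $\gamma$. For bits $z_1,\dots,z_L$,
$$z_1\oplus\dots\oplus z_L=\sum_{\emptyset\ne A\subseteq[L]}(-2)^{|A|-1}\prod_{i\in A}z_i.$$
So XOR has degree at most $k$ modulo $q$. Each $\rho(X_e)$ is therefore a polynomial over $\mathbb Z_q$ of degree at most $k^2$ in the input bits. There are at most $(kLm_0+1)^{k^2}\le R$ such monomials.

Olson's theorem [Ols69] states that, for a prime power $q$, any $1+R(q-1)$ elements of $\mathbb Z_q^R$ have a nonempty subsequence with sum zero. So some nonempty subfamily $\mathcal E$ satisfies
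$$\sum_{e\in\mathcal E}\rho(X_e)\equiv0\pmod q\quad\text{on every input}.$$
Each $\rho(X_e)$ is nonconstant, so $|\mathcal E|\ge2$.

Pick $e_0\in\mathcal E$ and condition on $X_{e_0}=z$. We implement the conditioning by solving for one label in $e_0$. Each of the other bits $\rho(X_e)$ then depends on $z$ and on at most $2kL$ input bits. These bits remain $w$-wise independent with mean $\gamma$. Their sum is $-\rho(z)$ modulo $q$, which we can make $0$ or $-1$ by the choice of $z$.

Concatenate $q$ independent copies, choosing the values $z$ so that the total is $a$. This gives $\nu_a$, with $N=q(|\mathcal E|-1)$. ∎

**Layout.** Let $C$ be a large absolute constant, and let $\ell$ be the least power of two with $\ell\ge C2^kN^3$. If $n<4N^2\ell$, then $\log n=O(k^2\log\log n)$ and the general sampler again suffices. For fixed $k$, this case does not arise once $n$ is large. So assume $n\ge4N^2\ell$.

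Divide the coordinates into arrays with $\ell$ rows and $N$ columns, leaving fewer than $N\ell$ coordinates over. In each array, call $F=\lfloor\ell/(2N)\rfloor$ rows *fresh* and the others *seed rows*. Fill the fresh rows and the leftover coordinates with independent bits of law $\pi$, which we call fresh bits.

Each array has at least as many seed rows as fresh bits. There are also at least $n/(4N)\ge N\ell$ seed rows in total. So we can assign every fresh bit to a seed row, with at most two per row.

Number the seed rows $1,\dots,J$, and let $y_j$ be the sum of the fresh bits assigned to row $j$. Following the telescoping construction of [Bab87, BL87], put $u_0=0$ and $u_J=b$, and choose $u_1,\dots,u_{J-1}\in\mathbb Z_q$ uniformly. Draw row $j$ from $\nu_{u_j-u_{j-1}-y_j}$.

The total weight is now $b$ modulo $q$, and each entry depends on $O(k^3)$ input bits.

**Noise.** Apply to each column an independent copy of a random map $\Phi:\{0,1\}^\ell\to\{0,1\}^\ell$ with three properties:

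1. It preserves the weight modulo $q$.
2. It preserves $\pi^\ell$ exactly.
3. Suppose the $F$ fresh entries have law $\pi^F$ and the other entries are fixed arbitrarily. Then flipping one fixed entry changes the output law by at most $1/(8N)$ in total variation.

We construct $\Phi$ below. Let $P_b$ be the final output law, and let $\bar P=\frac1q\sum_bP_b$.

**Error.** When $b$ is uniform, the seed rows are independent of each other and of the fresh bits. Each has law $\nu=\frac1q\sum_a\nu_a$, which is $w$-wise independent with mean $\gamma$. We replace the seed rows, one at a time, by samples from $\pi^N$.

Consider one replacement, and fix all the other seed rows. Given the value $z\in\{0,1\}^N$ of the row being replaced, the output law of its array is
$$\bigotimes_{i=1}^N(\alpha_i+z_i\beta_i).$$
Here each $\alpha_i$ is a probability measure. By property 3, each $\beta_i$ is a signed measure of $\ell_1$-norm at most $1/(4N)$.

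Expand the product as a polynomial in $z$. Its terms of degree at most $w$ have the same expectation under $\nu$ and $\pi^N$. The replacement therefore changes the output law by at most
$$\sum_{j>w}\binom Nj(4N)^{-j}\le4^{-w}.$$
After all the replacements the output law is exactly $\mu_\gamma$, by property 2. Hence $\|\bar P-\mu_\gamma\|\le n4^{-w}$.

By property 1, $P_b$ is $\bar P$ conditioned on $|x|\equiv b\pmod q$. This event has probability $1/q$ under $\bar P$. Thus
$$\|P_b-\mu_{\gamma,q,b}\|\le2qn4^{-w}\le1/n.$$

**An adaptive map $\Phi$.** We permute the column with the swap-or-not shuffle of Hoang, Morris and Rogaway [HMR12], and recall their analysis. Identify the positions with $\mathbb F_2^{\log\ell}$. In each round, choose a uniform key $\kappa$ and swap each pair $\{i,i\oplus\kappa\}$ independently with probability $1/2$. Properties 1 and 2 are clear.

Condition on the keys and on the trajectories of $j<\ell/2$ entries. Let $p$ be the conditional law of the position of one further entry, on the $\ell-j$ free positions. In one round, any two free positions are paired with probability $1/\ell$, and their values of $p$ are then averaged. The other values are only moved.

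So the expectation of $\sum_i(p(i)-1/(\ell-j))^2$ is multiplied in each round by $1-(\ell-j)/(2\ell)\le3/4$. Apply Cauchy–Schwarz and add up the errors one entry at a time. After $t$ rounds, the positions of any set of at most $\ell/2$ entries are jointly $\ell^{3/2}(3/4)^{t/2}$-close to uniform.

Take $t=O(\log\ell)$ and track the entries carrying the less frequent symbol. Then $\Phi(x)$ is $1/\ell$-close to uniform on the slice of $x$. The change in property 3 is therefore at most
$$2/\ell+\big\|\mathrm{Bin}(F,\gamma)-(1+\mathrm{Bin}(F,\gamma))\big\|=2/\ell+O\big(\sqrt{2^k/F}\big)\le1/(8N),$$
provided $C$ is large enough.

An output traces its position backward, reading one key and one coin per round. It then evaluates one entry. The depth is $O(\log^2\ell+k^3)=O(k^4(\log\log n)^2)$.

**A local map $\Phi$ for fixed $k$.** Cut the column into an even number of segments of length $t$, where $t=\Theta_k(\log\ell)$ is a sufficiently large power of two. The *residue* of a string is its weight modulo $q$.

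Define a *refresh* of a pair of segments as follows. Let $p_a$ be the probability of residue $a$ under $\pi^{2t}$. Let $c_a$ be the largest multiple of $2^{-t}$ not exceeding $1/p_a$. On an input of residue $a$, output each string $y$ of residue $a$ with probability $c_a\pi^{2t}(y)$. With the remaining probability $1-c_ap_a\le2^{-t}$, keep the input.

A refresh preserves the residue and the law $\pi^{2t}$. It can be implemented exactly with $(2k+1)t$ random bits. Let $\Phi$ first refresh the pairs $(1,2),(3,4),\dots$, and then the pairs $(2,3),(4,5),\dots$, cyclically. Properties 1 and 2 hold.

Up to error $\ell2^{-t}$, every refresh resamples its pair conditioned on the residue. Under $\pi^t$, each residue has probability $(1\pm2^{-\Omega_k(t)})/q$. So after the first layer, the residues of the even segments are independent, and each is $2^{-\Omega_k(t)}$-close to uniform. It follows that the residues of the second-layer pairs are $\ell2^{-\Omega_k(t)}$-close to uniform subject to their total.

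Thus $\Phi(x)$ is $\ell2^{-\Omega_k(t)}$-close to a law that depends only on $|x|\bmod q$. The fresh entries make $|x|\bmod q$ uniform up to error $2^{-\Omega_k(F)}$. This gives property 3.

Each output depends on $4t$ entries and on the random bits of three refreshes. The locality is $O_k(\log\ell)=O_k(\log\log n)$. ∎

## 8. Consequences and remaining questions

**Proof of Corollary 4.** The upper bounds come from the general $O(\log n)$ sampler and from Theorem 2. For majority, the last output reads the bits that choose the weight.

For the lower bounds we apply Theorem 1, where $q\le4^d\le n^{1/100}$. Each component gives any one weight $1\le j\le n-1$ probability $O(n^{-1/3})$. This settles slices, even for error $1-n^{-\Omega(1)}$.

A depth-$d$ sampler for $(x,y)=(x,\mathrm{MAJ}(x))$ gives a depth-$2d$ sampler for the uniform distribution on $\{|x|>n/2\}$: output the bits $x_i\oplus y\oplus1$.

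This distribution and $\mu_{1/2,p,0}$ are concentrated on weights $n/2\pm n^{2/3}$. Components with $\gamma\ne1/2$ give this window mass $o(1)$. A component with $\gamma=1/2$ has $q$ a power of two. It gives mass $1/2+o(1)$ to $\{|x|>n/2\}$. It gives mass $1/p'+o(1)$ to the weights divisible by a fixed odd $p'$. In the range of (c), it gives mass at most $1/2+o(1)$ to the weights divisible by four. So in each case the error is at least $1/2-o(1)$. ∎

**Proof of Corollary 5.** Let $d=\mathrm{depth}_\varepsilon(D)$. If $d\le c\sqrt{\log n}$, parts (a) and (b) of Theorem 1 give $\kappa_{\varepsilon_2}(D)\le2d$. Otherwise $\kappa_{\varepsilon_2}(D)=O(\log n)=O(d^2)$.

For the upper bound, let $k=\kappa_{\varepsilon_1}(D)$. The mixture has $2^{O(k)}$ components. Choose one using $O(k)$ shared bits, with error at most $(\varepsilon-\varepsilon_1)/2$, and apply Theorem 2. ∎

**Data structures.** Suppose the subsets of $[n]$ of size $n/2$ are stored in $m$ bits, with membership answered by $d$ adaptive bit probes. Following [Vio12], run the query algorithm on uniformly random memory. The resulting forest has overlap at least $\binom n{n/2}2^{-m}$ with $U_{n/2}$. Theorem 3 gives
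$$m\ge n-O(d).$$
This contains both earlier bounds: $m\ge n-0.01\log n$ when $d$ is a small multiple of $\log n$ [Vio12], and $m\ge n-O(1)$ when $d$ is constant [KOW24].

**What remains open.** We do not know whether odd divisors of $a(2^d-a)$ can really occur as moduli at depths between $c\sqrt{\log n}$ and $c\log n$. The conjecture of [KOW25b] also covers exact sampling and the form of the mixing weights, which we do not treat. Our lower bounds rely on the input bits being unbiased.
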